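\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\as}{\alpha_{\rm s}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Gaussian concentration of the number of solutions\\
of random satisfiability formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Z$ be the number of solutions of a random $k$-satisfiability formula with $n$ variables and clause density $\alpha$, where $k\ge3$ and $\alpha$ is any density below the satisfiability threshold $\as$. We prove that, conditionally on $Z\ge1$, the probability that $\log Z$ deviates from its mean by at least $s$ is at most $2\exp(-c_k(\as-\alpha)^2s^2/n)$, for large $n$ and all $s\ge0$. For fixed $\alpha$, both tails satisfy Gaussian lower bounds as well, for $s$ up to a constant times $n$. In particular, a small deviation $\delta$ of $(1/n)\log Z$ from its limit has conditional probability $e^{-\Theta(\delta^2n)}$. This strengthens a theorem of Abbe and Montanari, which gives no rate and excludes a countable set of densities.

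The proof combines a procedure for repairing partial solutions with reverse hypercontractivity and the interpolation method.
\end{abstract}

\section{Introduction and main results}

Random $k$-satisfiability ($k$-SAT) is a standard test case for the theory of phase transitions in combinatorial structures. Friedgut \cite{Fri} showed that the probability of satisfiability drops abruptly as the number of clauses per variable grows, but his theorem allows the location of the drop to move with the number $n$ of variables. Convergence of this location to a constant $\as=\as(k)$ was proved for large $k$ by Ding, Sly and Sun \cite{DSS}, and recently for all $k\ge3$ by Carenini \cite{Car}. See \cite{OAI1,Pan2} for other proofs, and \cite{AV} for the value of $\as$.

Below the threshold, the next question concerns the number $Z$ of solutions. Statistical physics predicts that the clause density $\alpha$ determines $Z$ to leading exponential order: there should be a number $\phi(\alpha)$ such that, for every $\delta>0$,
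\begin{equation}\label{eq:lln}
\lim_{n\to\infty}\pp\{|n^{-1}\log Z-\phi(\alpha)|>\delta\}=0 .
\end{equation}
Abbe and Montanari \cite{AM} proved \eqref{eq:lln} outside a countable set of densities, assuming that unsatisfiability has probability $O((\log n)^{-1-\varepsilon})$. That assumption now holds for all $\alpha<\as$, by Chebyshev's inequality and the linear variance bounds of \cite{OAI2} for the time at which satisfiability is lost. Their theorem gives no rate in \eqref{eq:lln}. More is known in parts of the range. For $k=2$ the limit is explicit \cite{ACH} and $\log Z$ is asymptotically normal \cite{CCM}. For $k\ge3$ the limit equals the Bethe prediction up to the Gibbs uniqueness threshold \cite{CCG}. He, Li and Yang \cite{HLY} extended this, for large $k$, up to the condensation threshold.

Here we determine the order of the logarithm of both tails of $\log Z$, for every $k\ge3$ and every $\alpha\in(0,\as)$. Our main result is the inequality
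\begin{equation}\label{eq:intro}
\pp\big\{\,|\log Z-\E[\log Z\mid Z\ge1]|\ge s\ \big|\ Z\ge1\big\}
\le 2\exp\Big(-c_k(\as-\alpha)^2\,\frac{s^2}{n}\Big),
\end{equation}
valid for large $n$ and all $s\ge0$. For fixed $\alpha$ the exponent $s^2/n$ is optimal on every scale from $\sqrt n$ to $n$. We also prove \eqref{eq:lln} with no exceptional densities. Together, these results show that \eqref{eq:lln} fails with exponentially small probability once unsatisfiable formulas are discarded. To our knowledge, no exponential bound of this kind was known throughout the satisfiable phase for any $k\ge3$.

If violated clauses were merely penalized, an inequality like \eqref{eq:intro} would follow from bounded differences. Hard constraints behave differently. With polynomially small probability the formula contains all $2^k$ clauses on some $k$ variables, so the conditioning in \eqref{eq:intro} is necessary. At a similar cost in probability, it contains small subformulas that force the values of some variables. We must exclude that such defects leave the formula satisfiable while removing far more solutions than expected.

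The proof has two parts. First, we delete a few clauses and reinsert them one at a time. When a clause is too costly to reinsert, we fix one of its variables according to a solution of the whole formula, and reconsider the clauses affected by that choice. This process is subcritical. Combined with reverse hypercontractivity, it confines $\log Z$ between the medians of $\log Z$ at two nearby densities. Second, we show that the median is a Lipschitz function of the number of clauses, down to increments of order $\sqrt n$. The key point is that few variables are nearly frozen under the uniform measure on solutions. We detect such variables using small gadgets that occur naturally in the formula.

Several ideas come from earlier work. Simulating a short clause by several full clauses goes back to \cite{Fri}; it is used in \cite{AM} and is central in \cite{Car}. Deletion arguments that pass from approximate to exact satisfiability appear in \cite{OAI3,Pan2}. Our analysis of the repair procedure is inspired by the witness trees of Moser and Tardos \cite{MT}. The interpolation method is due to Guerra and Toninelli \cite{GT} and, for $k$-SAT, to Franz and Leone \cite{FL}; we use the discrete form of \cite{BGT}. Interpolating between blocks of different types, to obtain a concavity property, follows Salez \cite{Sal}.

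\section{Random $k$-SAT}

We fix $k\ge3$. Logarithms are natural, and $\log0=-\infty$.

\begin{definition}
A clause is a set of $k$ literals on distinct variables, read as their disjunction. Let $C_k(n)$ be the set of clauses on $n$ variables. The formula $F(n,\alpha)$ contains each clause independently with probability $\alpha n/|C_k(n)|$. The formula $F_m=(c_1,\dots,c_m)$ consists of $m$ independent uniform clauses.
\end{definition}

We write $S(F)\subseteq\{0,1\}^n$ for the set of solutions of $F$, $Z(F)=|S(F)|$, and $V_F(x)$ for the number of clauses violated by $x$. Literals and clauses are identified with the sets of assignments satisfying them. Thus $\mu(\ell)$ is the probability that the literal $\ell$ is true under a measure $\mu$. For a function $g$, we write $\mu(g)$ for its mean.

We use the threshold theorem \cite{Car,OAI1}: there is $\as\in(0,2^k\log2]$ such that the probability that $F_{\lfloor\alpha n\rfloor}$ is satisfiable tends to $1$ for $\alpha<\as$, and to $0$ for $\alpha>\as$.

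\begin{definition}
For $\beta>0$, let $Z_\beta(F)=\sum_xe^{-\beta V_F(x)}$, and set
\[
\phi_\beta(\alpha)=\lim_{n\to\infty}\frac1n\E\log Z_\beta(F_{\lfloor\alpha n\rfloor}),
\qquad
\phi(\alpha)=\lim_{\beta\to\infty}\phi_\beta(\alpha)=\inf_\beta\phi_\beta(\alpha).
\]
\end{definition}

The first limit exists by \cite{FL,BGT}, and is given by the M\'ezard--Parisi formula \cite{Pan1}, which we do not need. Since $\log Z_\beta$ has bounded differences and $Z_\beta\ge Z$, we have $0\le\phi(\alpha)\le\log2$ for $\alpha<\as$.

\begin{thm}\label{thm:main}
There is $c_k>0$, depending only on $k$, with the following properties. Let $\alpha\in(0,\as)$, $Z=Z(F(n,\alpha))$ and $\psi_n=n^{-1}\E[\log Z\mid Z\ge1]$.
\begin{itemize}
\item[(i)] For $n\ge n_0(k,\alpha)$ and all $s\ge0$,
\[
\pp\{|\log Z-n\psi_n|\ge s\mid Z\ge1\}\le2\exp\big(-c_k(\as-\alpha)^2s^2/n\big).
\]
\item[(ii)] There are $c,C>0$, depending on $k$ and $\alpha$, such that for large $n$, all $0\le s\le cn$ and either sign,
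\[
\pp\{\pm(\log Z-n\psi_n)\ge s\mid Z\ge1\}\ge c\exp(-Cs^2/n).
\]
\item[(iii)] We have $\psi_n\to\phi(\alpha)$. Moreover, for $0<\alpha'<\alpha$,
\[
0\le\phi(\alpha')-\phi(\alpha)\le\frac{\alpha-\alpha'}{c_k(\as-\alpha)}.
\]
\end{itemize}
\end{thm}

Taking $s=\delta n/2$ in (i) and $s=2\delta n$ in (ii) gives the rate in \eqref{eq:lln}.

\begin{cor}
For each $\alpha\in(0,\as)$ there are $c,C,\delta_0>0$ such that, for every fixed $\delta\in(0,\delta_0)$ and all large $n$,
\[
e^{-C\delta^2n}\le\pp\{|n^{-1}\log Z-\phi(\alpha)|>\delta\}-\pp\{Z=0\}\le e^{-c\delta^2n}.
\]
\end{cor}

\begin{remark}
Parts (i) and (iii) also hold for $F_{\lfloor\alpha n\rfloor}$, with the same proof. We do not claim that the power of $\as-\alpha$ in (i) is optimal. We also do not prove the existence of a large deviation rate function, or treat the density $\alpha=\as$.
\end{remark}

Theorem \ref{thm:main} is proved in Section \ref{sec:final} from the next two theorems. Let $q(m)$ be the smallest median of $\log Z(F_m)$, with $q(m)=n\log2$ for $m\le0$. This is a non-increasing function of $m$. The first theorem expresses the fluctuations of $\log Z$ in terms of $q$.

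\begin{thm}\label{thm:window}
There are $f,c_0>0$ and an integer $K$, depending only on $k$, such that the following holds for large $n$. Suppose that $m\le2^kn$ and $\pp\{Z(F_m)\ge1\}\ge3/4$. Then, for every integer $1\le N\le fn$,
\begin{align*}
\pp\{-\infty<\log Z(F_m)<q(m+KN)-KN\}&\le4e^{-c_0N^2/n},\\
\pp\{\log Z(F_m)>q(m-KN)+KN\}&\le8e^{-c_0N^2/n}.
\end{align*}
\end{thm}

The proof is in Section \ref{sec:window}. It remains to show that $q$ has no steep drops.

\begin{thm}\label{thm:lip}
There is $C_k$ such that, whenever $m/n\to\alpha\in(0,\as)$,
\[
\limsup_{n\to\infty}\frac{q(m)-q(m+\lceil\sqrt n\,\rceil)}{\sqrt n}\le\frac{C_k}{\as-\alpha}.
\]
\end{thm}

Theorem \ref{thm:lip} is proved in Section \ref{sec:final}. It rests on two lemmas, proved in Sections \ref{sec:lln} and \ref{sec:frozen}.

\begin{lemma}\label{lem:lln}
If $m/n\to\alpha\in(0,\as)$, then $n^{-1}\log Z(F_m)\to\phi(\alpha)$ in probability.
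\end{lemma}

\begin{lemma}\label{lem:frozen}
For $\eta\in(0,1)$ and $\alpha\in(0,\as)$ there is $0<u\le C(k,\eta)/(\as-\alpha)$ with the following property. Let $m/n\to\alpha$. Let $\omega=\omega_n$ be a deterministic positive function on $\{0,1\}^n$ that depends on $o(n)$ coordinates and satisfies $\max|\log\omega|=o(n)$. When $F_m$ is satisfiable, let $\mu$ be the probability measure proportional to $\omega\one_{S(F_m)}$. Then, for an independent uniform literal $\ell$,
\[
\limsup_{n\to\infty}\pp\{Z(F_m)\ge1,\ \mu(\ell)<e^{-u}\}\le\eta .
\]
\end{lemma}

\section{A general concentration inequality}

The results above use one inequality for functions of the solution set. Fix the constants
\[
\kappa=\frac1{3k},\qquad B_0=k2^k,\qquad f=\frac{\exp(-e^3B_0)}{2k},\qquad
b=\frac12\Big(\frac f4\Big)^k,\qquad c_0=\frac1{80\cdot2^k},
\]
and an integer $K$ with $bK>2+2\log(1/\kappa)$. Throughout, $n$ is large in terms of $k$.

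\begin{definition}
A \emph{potential} is a nonnegative function $W$ of subsets of $\{0,1\}^n$, non-decreasing under inclusion, with the following property: whenever $W(S)>1$, at most $fn$ literals $\ell$ satisfy $W(S\cap\ell)<\kappa W(S)$. We write $z_W=\inf\{|S|:W(S)>1\}$.
\end{definition}

For $R\subseteq[m]$, let $F_m\setminus R$ be the formula obtained by deleting the clauses with indices in $R$.

\begin{lemma}\label{lem:repair}
Let $W$ be a potential, $m\le2^kn$, and $1\le N\le fn$ an integer. For every fixed $R\subseteq[m]$,
\[
\pp\big\{W(S(F_m\setminus R))>\kappa^{-N},\ \ 0<Z(F_m)<2^{-N}z_W\big\}\le e^{3|R|-2N}.
\]
\end{lemma}

\begin{thm}\label{thm:twoset}
Let $W$ be a potential, $1\le N\le fn$ an integer, and $m\le m'\le\min(m+N/6,\,2^kn)$. Then
\[
\pp\{W(S(F_m))>\kappa^{-N}\}\cdot\pp\{0<Z(F_{m'})<2^{-N}z_W\}\le e^{-c_0N^2/n}.
\]
\end{thm}

The cardinality of $S$ is not a potential, since all points of a large set can agree on many coordinates. We use two potentials that measure how well $S$ withstands further random constraints. Their parameters are an integer $M\ge1$ and reals $L>0$, $t\ge1$.
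\begin{itemize}
\item \emph{Random clauses.} With $c'_1,c'_2,\dots$ independent uniform clauses, let
\[
W_1(S)=\max_{0\le j\le M}e^{bj}\,\E\min\{1,\,|S\cap c'_1\cap\dots\cap c'_j|/L\}.
\]
\item \emph{Random fields.} Let $\ell_1,\ell_2,\dots$ be independent uniform literals. The \emph{field} $w_i(x)$ equals $1$ if $x$ satisfies $\ell_i$, and $e^{-t}$ otherwise. For $\nu:\{0,1\}^n\to[0,\infty)$, let
\[
U(\nu)=\max_{0\le j\le M}e^{bj}\,\E\Big[\Big(\sum_x\nu(x)w_1(x)\cdots w_j(x)\Big)^{1/t}\Big].
\]
Let $W_2(S)$ be the maximum of $U(\nu)$ subject to $0\le\nu\le\one_S/L$ and $\sum_x\nu(x)\le1$.
\end{itemize}
Write $|S|_w=\sum_{x\in S}w_1(x)\cdots w_M(x)$, and $\E_w$ for expectation over the fields. The choice $\nu=\one_S/\max(|S|,L)$ gives
\begin{equation}\label{eq:W2}
W_2(S)\ge e^{bM}\,\E_w\Big[\Big(\frac{|S|_w}{\max(|S|,L)}\Big)^{1/t}\Big].
\end{equation}

\begin{lemma}\label{lem:pot}
Both $W_1$ and $W_2$ are potentials, with $z_{W_1}\ge Le^{-bM}$ and $z_{W_2}\ge Le^{-tbM}$.
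\end{lemma}

Lemma \ref{lem:repair} and Theorem \ref{thm:twoset} are proved in Section \ref{sec:repair}, and Lemma \ref{lem:pot} in Section \ref{sec:window}.

\section{Proofs}

\subsection{Reverse hypercontractivity: A reminder}

Let $\Omega$ be a finite probability space. For a function $g$ on the product space $\Omega^m$, let $T_\tau g(x)$ be the mean of $g$ after each coordinate of $x$ is independently resampled with probability $1-e^{-\tau}$. Write $\|g\|_p=(\E g^p)^{1/p}$.

\begin{thm}[Mossel, Oleszkiewicz and Sen {\cite[Corollary 1.11]{MOS}}]
If $p'<p<1$, $\tau\ge\log\frac{1-p'}{1-p}$ and $g>0$, then $\|T_\tau g\|_{p'}\ge\|g\|_p$.
\end{thm}

Take $0<p<1$, $p'=p/(p-1)$ and $e^{-\tau}=(1-p)^2$. The reverse H\"older inequality then gives $\E[h\,T_\tau g]\ge\|h\|_p\|g\|_p$ for positive $g,h$, and this extends to indicators by continuity. Thus, if $X'$ is obtained from a random $X\in\Omega^m$ by resampling each coordinate with probability $1-(1-p)^2$, then
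\begin{equation}\label{eq:rhc}
\pp\{X\in\mathcal A\}\,\pp\{X\in\mathcal B\}\le\pp\{X'\in\mathcal A,\ X\in\mathcal B\}^p
\qquad\text{for all }\mathcal A,\mathcal B\subseteq\Omega^m.
\end{equation}

We will also use the following elementary fact. If a set contains more than $\eta n$ literals and $n\ge4k/\eta$, a uniform clause is contained in it with probability at least
\begin{equation}\label{eq:inside}
\big((\eta n-2k)/(2n)\big)^k\ge(\eta/4)^k .
\end{equation}

\subsection{Proofs of Lemma \ref{lem:repair} and Theorem \ref{thm:twoset}}\label{sec:repair}

\begin{proof}[Proof of Lemma \ref{lem:repair}]
Let $r=|R|$. We may assume $r<N$, since otherwise the bound exceeds $1$. Suppose that the event in the lemma occurs, and choose a solution $y$ of $F_m$.

\medskip\noindent\emph{The repair procedure.}
We maintain a set $\pi$ of literals true under $y$, a set $A\subseteq[m]$ of active indices, and a first-in first-out queue of indices outside $A$. Let $x^\pi$ be the assignment obtained from $x$ by making the literals of $\pi$ true, and put
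\[
S(A,\pi)=\{x\in\{0,1\}^n:\ x^\pi\text{ satisfies }c_i\text{ for all }i\in A\}.
\]
Initially $\pi=\emptyset$, $A=[m]\setminus R$, and the queue lists $R$ in increasing order. A step removes the first index $i$ from the queue and, with $S=S(A,\pi)$, does one of the following.
\begin{itemize}
\item[(a)] Suppose that $c_i$ contains a literal of $\pi$, or a literal $\ell$ whose variable does not occur in $\pi$ and for which $W(S\cap\ell)\ge\kappa W(S)$. Then add $i$ to $A$.
\item[(b)] Otherwise $i$ \emph{fails}, and is discarded for good. Choose a literal $u\in c_i$ true under $y$. Its variable does not occur in $\pi$, because $c_i\cap\pi=\emptyset$. Add $u$ to $\pi$. Move all $i'\in A$ with $\neg u\in c_{i'}$ from $A$ to the end of the queue, in increasing order.
\end{itemize}
In case (a), the new set $S(A,\pi)$ contains $S$ or $S\cap\ell$. In case (b) it contains $S$, because no clause that stays active contains $\neg u$. Hence $W(S(A,\pi))>1$ during the first $N$ steps.

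Every discarded clause is satisfied by $\pi$. If the queue empties after fewer than $N$ steps, the final set is therefore $\{x:x^\pi\in S(F_m)\}$. Its size is at least $z_W$ and at most $2^NZ(F_m)$, contrary to our assumption. So at least $N$ entries are made in the queue, counting the initial ones and counting repetitions. We stop the procedure when the $N$-th entry is made.

\medskip\noindent\emph{Transcripts.}
The \emph{transcript} of this run consists of:
\begin{itemize}
\item the steps $1\le\tau_1<\dots<\tau_p\le N$ at which failures occur;
\item the literals $u_1,\dots,u_p$ added to $\pi$;
\item the blocks $I_1,\dots,I_p\subseteq[m]$ of indices moved to the queue, the last one truncated so that $\sum_j|I_j|=N-r$.
\end{itemize}
A transcript determines the order of the queue. It therefore determines the distinct failing indices $e_1,\dots,e_p$, and the state $(A_j,\pi_j)$ in which $e_j$ is examined. Note that
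\begin{equation}\label{eq:order}
A_j\cap\{e_1,\dots,e_j\}=\emptyset .
\end{equation}

Fix a transcript that can arise. We bound the probability that it does arise, for some choice of $y$ and of the literals $u_j$. Let $S_j=S(A_j,\pi_j)$. If $W(S_j)>1$, put
\[
B_j=\{\neg u_1,\dots,\neg u_{j-1}\}\cup\{\ell:W(S_j\cap\ell)<\kappa W(S_j)\},
\]
and otherwise put $B_j=\emptyset$. Then $|B_j|\le2fn$, and $B_j$ is a function of $(c_i)_{i\in A_j}$. For $i\in[m]$, put
\[
L_i=\{\neg u_j:i\in I_j\}\cup\{u_j:i=e_j\}.
\]
The literals $u_j$ have distinct variables and $e_j\notin I_j$, so $\sum_i|L_i|=N-r+p$. If the transcript arises, then $L_i\subseteq c_i$ for all $i$, and $c_{e_j}\subseteq B_j$ for all $j$.

A uniform clause contains $L_i$ with probability at most $(k/2n)^{|L_i|}$. Suppose that it does, and that $|L_i|<k$. A randomly chosen remaining literal of the clause is then uniform among at least $n$ literals. So the clause lies in a given set of at most $2fn$ literals with conditional probability at most $2f$.

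Reveal the non-failing clauses first, and then $c_{e_p},c_{e_{p-1}},\dots,c_{e_1}$, in this order. By \eqref{eq:order}, the set $B_j$ is known before $c_{e_j}$ is revealed. We thus gain a factor $2f$ for each $j$ with $|L_{e_j}|<k$. If $|L_{e_j}|=k$, then $e_j$ belongs to $k-1\ge2$ blocks. The number of such $j$ is consequently at most
\[
\varrho=\sum_{j=1}^p|I_j\cap(I_1\cup\dots\cup I_{j-1})|.
\]
Hence the probability of the transcript is at most
\begin{equation}\label{eq:transcript}
(k/2n)^{N-r+p}\,(2f)^{p-\varrho}.
\end{equation}

\medskip\noindent\emph{Summation.}
Given the earlier blocks, whose union $O$ has size at most $N\le fn$, we have
\[
\Big(\frac k{2n}\Big)^h\sum_{I\subseteq[m],\,|I|=h}(2f)^{-|I\cap O|}
\le\frac1{h!}\Big(\frac k{2n}\Big(m+\frac N{2f}\Big)\Big)^h\le\frac{B_0^h}{h!}.
\]
There are at most $\binom Np$ choices of the $\tau_j$ and $(2n)^p$ choices of the $u_j$. Summing \eqref{eq:transcript} and using the multinomial theorem, we obtain the bound
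\[
\sum_{p}\binom Np(2kf)^p\,\frac{(B_0p)^{N-r}}{(N-r)!}
\le e^{-3(N-r)}\sum_p\binom Np\big(2kf\exp(e^3B_0)\big)^p
\le e^{-3(N-r)}2^N .
\]
Here we used $x^h/h!\le e^{-3h}\exp(e^3x)$ and the definition of $f$. The last expression is at most $e^{3r-2N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twoset}]
Let $p=N/(40\cdot2^kn)$. Let $F$ be distributed as $F_{m'}$. Obtain $F'$ by resampling the clauses in a random set $R_0$, which contains each index independently with probability $1-(1-p)^2\le2p$. Put $R=R_0\cup\{m+1,\dots,m'\}$. This set is independent of $F$.

Let $\mathcal A$ be the set of formulas whose first $m$ clauses have a solution set of potential larger than $\kappa^{-N}$. Let $\mathcal B=\{0<Z<2^{-N}z_W\}$. If $F'\in\mathcal A$, then $W(S(F\setminus R))>\kappa^{-N}$ by monotonicity. Lemma \ref{lem:repair} therefore gives
\[
\pp\{F'\in\mathcal A,\ F\in\mathcal B\}\le\E e^{3|R|-2N}
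\le\exp\big(2pm'(e^3-1)+N/2-2N\big)\le e^{-N/2}.
\]
By \eqref{eq:rhc}, the product in the theorem is at most $e^{-pN/2}=e^{-c_0N^2/n}$.
\end{proof}

\subsection{Proofs of Lemma \ref{lem:pot} and Theorem \ref{thm:window}}\label{sec:window}

\begin{proof}[Proof of Lemma \ref{lem:pot}]
Monotonicity is clear. The bounds on $z_W$ follow from $W_1(S)\le e^{bM}|S|/L$ and $W_2(S)\le e^{bM}(|S|/L)^{1/t}$. For either function $W$, suppose that $W(S)>1$ and that more than $fn$ literals are \emph{bad}, meaning $W(S\cap\ell)<\kappa W(S)$.

Consider $W_1$. The term $j=0$ is at most $1$, so the maximum is attained at some $j\ge1$. Conditioning on the first clause gives $W_1(S)\le e^b\,\E W_1(S\cap c)$ for a uniform clause $c$. The function $W_1$ is subadditive under unions. Hence, if all literals of $c$ are bad, then $W_1(S\cap c)\le k\kappa W_1(S)\le W_1(S)/2$. By \eqref{eq:inside}, this happens with probability at least $2b$. We obtain $1\le e^b(1-b)$, which is false.

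For $W_2$, let $\nu$ attain the maximum. As before, $U(\nu)\le e^b\,\E U(\nu w_1)$. The function $U$ is monotone, subadditive and homogeneous of degree $1/t$. Also $\nu w_1\le\nu\one_{\ell_1}+e^{-t}\nu$. If $\ell_1$ is bad, it follows that
\[
U(\nu w_1)\le W_2(S\cap\ell_1)+e^{-1}U(\nu)\le(\kappa+e^{-1})U(\nu)\le U(\nu)/2 .
\]
This happens with probability at least $f/2\ge2b$, which gives the same contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:window}]
We use $W_1$ with $M=KN$. By Lemma \ref{lem:pot}, $2^{-N}z_{W_1}>Le^{-KN}$. Fix $i\ge0$ and let $p=\pp\{Z(F_{i+M})\ge L\}$. With probability at least $p/2$, the conditional probability of this event given $F_i$ is at least $p/2$. If $p\ge2e^{-2N}$, we then have $W_1(S(F_i))\ge e^{bM-2N}>\kappa^{-N}$. Theorem \ref{thm:twoset} shows that, for $i\le2^kn$,
\begin{equation}\label{eq:pair}
p\ge2e^{-2N}\quad\Longrightarrow\quad p\cdot\pp\{0<Z(F_i)\le Le^{-KN}\}\le2e^{-c_0N^2/n}.
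\end{equation}

For the first inequality we may assume $q(m+M)>-\infty$. Apply \eqref{eq:pair} with $i=m$ and $L=e^{q(m+M)}$, so that $p\ge1/2$.

For the second we may assume $m>M$, since otherwise the event is empty. Take $i=m-M$ and $L=e^{q(i)+KN}$. If $p<2e^{-2N}$, the claim is immediate. Otherwise \eqref{eq:pair} applies, and $\pp\{0<Z(F_i)\le e^{q(i)}\}\ge1/2-1/4$. Thus $p\le8e^{-c_0N^2/n}$.
\end{proof}

\subsection{Interpolation and proof of Lemma \ref{lem:lln}}\label{sec:lln}

Fix $\alpha\in(0,\as)$. Write $d=\as-\alpha\le2^k$, $\phi=\phi(\alpha)$ and $\phi_\beta=\phi_\beta(\alpha)$. We interpolate in a slightly perturbed model. The perturbation will be needed in Section \ref{sec:frozen}.

\begin{definition}
Fix an integer $J\ge2$. A literal $y$ is a \emph{hub} of $F$ if exactly one clause contains $\neg y$, exactly $J$ clauses contain $y$, and every other variable of these $J$ clauses occurs only once in $F$. The $v=1+J(k-1)$ variables of these $J$ clauses are the \emph{private} variables of the hub. Let $H_F(x)$ be the number of hubs that are false under $x$.
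\end{definition}

Distinct hubs have disjoint sets of private variables, so $0\le H_F\le n$. Adding a clause destroys only hubs with a private variable in that clause. It creates only hubs whose own variable is in that clause. Therefore
\begin{equation}\label{eq:Hlip}
|H_{F\wedge c}(x)-H_F(x)|\le k\qquad\text{for all }F,c,x.
\end{equation}

For $\theta\in\{0,1\}$ and $\beta,t>0$, define
\[
\Phi_\theta(n,m,j)=\E\log\sum_{x\in\{0,1\}^n}\exp\Big(-\beta V_{F_m}(x)+\theta H_{F_m}(x)-t\sum_{i\le j}x_i\Big).
\]
This is non-increasing in $j$, and it changes by at most $\beta+k$ when $m$ changes by one. The associated Gibbs measure is the probability measure proportional to the summand. We abbreviate $\Phi_\theta(n,j)=\Phi_\theta(n,\lfloor\alpha n\rfloor,j)$, and set
\[
\phi_\beta^+=\limsup_{n\to\infty}\Phi_1(n,0)/n\le2 .
\]
The model is invariant under permutations and sign changes of the variables beyond the first $j$. Hence, if $\mu$ is the Gibbs measure and $\ell$ is a uniform literal on those variables,
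\begin{equation}\label{eq:field}
\Phi_\theta(n,m,j)-\Phi_\theta(n,m,j+1)=-\E\log\big(\mu(\ell)+e^{-t}\mu(\neg\ell)\big).
\end{equation}

\begin{lemma}\label{lem:interp}
If $n=n_1+n_2$, $n_1,n_2\ge k$ and $j\le n_2$, then
\[
\Phi_\theta(n,j)\ge\Phi_\theta(n_1,0)+\Phi_0(n_2,j)-2k^2\alpha\theta n_2-O(\sqrt n),
\]
where the implied constant depends only on $k,\alpha,\beta$.
\end{lemma}

\begin{proof}
Let $D_2$ consist of the first $n_2$ variables, and $D_1$ of the others. Let $P$ be the uniform law on clauses. Let $P'$ choose the block $D_i$ with probability $n_i/n$, and then a uniform clause on that block. The total variation distance between $P$ and $P'$ is at most $kn_2/n$. We change the law of the $\lfloor\alpha n\rfloor$ clauses from $P$ to $P'$, one clause at a time.

Condition on all clauses but one, and let $\mu$ be their Gibbs measure. By \eqref{eq:Hlip}, adding a clause $c$ changes the logarithm of the partition function by
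\[
\log\big(1-(1-e^{-\beta})(1-\mu(c))\big)+\xi(c),\qquad|\xi(c)|\le k\theta .
\]
The means of $\xi$ under $P$ and $P'$ differ by at most $2k^2\theta n_2/n$. If the $k$ literals of $c$ are drawn independently from the literals on a set $D$ of variables, the first term has mean
\[
-\sum_{l\ge1}\frac{(1-e^{-\beta})^l}{l}\,\mu^{\otimes l}\big(Q_{D,l}^k\big).
\]
Here $Q_{D,l}$ is the fraction of those literals that are false under all of $l$ independent samples from $\mu$. Requiring distinct variables changes this mean by at most $\beta k^2/|D|$. We have $Q_{[n],l}=\sum_i(n_i/n)Q_{D_i,l}$. By convexity of $Q\mapsto Q^k$, the mean of the first term under $P$ is at least its mean under $P'$, minus $O(1/n)$.

Summing over the clauses gives a total error of at most $2k^2\alpha\theta n_2+O(1)$. When all clauses have law $P'$, the partition function factorizes over the two blocks. Dropping the term $\theta H\ge0$ on $D_2$ can only decrease it. Finally, the number of clauses on $D_i$ differs from $\lfloor\alpha n_i\rfloor$ by $O(\sqrt n)$ in mean.
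\end{proof}

The next lemma says that a strong field costs only a small fraction of its strength.

\begin{lemma}\label{lem:cheap}
For $\eta\in(0,1)$ there are $t=C(k,\eta)/d\ge2$ and $\sigma_0>0$, independent of $J$, such that for all $\beta\ge t$ and $0<\sigma\le\sigma_0$,
\[
\liminf_{n\to\infty}\frac{\Phi_0(n,\lfloor\sigma n\rfloor)}n\ge\phi_\beta-4\eta t\sigma,\qquad
\limsup_{n\to\infty}\frac{\Phi_1(n,\lfloor\sigma n\rfloor)}n\ge\phi_\beta^+-4\eta t\sigma .
\]
\end{lemma}

\begin{proof}
Set
\[
\zeta=\frac{\eta^2}2\Big(\frac\eta4\Big)^k,\qquad\rho=\frac{\zeta d}{16}\le\frac12,\qquad
t=\frac{2+2k^22^k}{\eta\rho},\qquad\sigma_0=\frac\rho2 .
\]
We first show that
\begin{equation}\label{eq:absorb}
\Phi_0(n,\lfloor\rho n\rfloor)\ge-3\eta t\rho n-o(n).
\end{equation}
Take $j\le n/2$, and let $\mu$ be the Gibbs measure of $\Phi_0(n,m,j)$. Among the literals on variables beyond the first $j$, let $g$ be the fraction with $\mu(\ell)<e^{-\eta t}$. If $\pp\{g>\eta\}\le\eta$, then $\E g\le2\eta$, and \eqref{eq:field} gives
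\begin{equation}\label{eq:alt1}
\Phi_0(n,m,j)-\Phi_0(n,m,j+1)\le\eta t+t\,\E g\le3\eta t .
\end{equation}
Suppose instead that $\pp\{g>\eta\}>\eta$. By \eqref{eq:inside}, a new clause consists of such literals with probability at least $\eta(\eta/4)^k$. It then multiplies the partition function by at most $ke^{-\eta t}+e^{-\beta}\le e^{-\eta t/2}$. Thus, in this case,
\begin{equation}\label{eq:alt2}
\Phi_0(n,m,j)-\Phi_0(n,m+1,j)\ge\zeta t .
\end{equation}

Start at $m=\lfloor(\alpha+d/2)n\rfloor$ and $j=0$, where $\Phi_0\ge-o(n)$ because $\alpha+d/2<\as$. Repeat the following move: decrease $m$ by one, and then increase $j$ by one if \eqref{eq:alt1} holds at the new point. Stop when $j=\lfloor\rho n\rfloor$ or $m=\lfloor\alpha n\rfloor$. A move that increases $j$ loses at most $3\eta t$, and any other move gains at least $\zeta t$, by \eqref{eq:alt2}. If we stopped with $j<\lfloor\rho n\rfloor$, the final value would be at least
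\[
tn\big(\zeta(d/2-\rho)-3\eta\rho\big)-o(n)\ge tn\zeta d/4-o(n)\ge n-o(n).
\]
This is impossible, since $\Phi_0\le n\log2$. So we reach $j=\lfloor\rho n\rfloor$ at some $m\ge\lfloor\alpha n\rfloor$. As $\Phi_0$ is non-increasing in $m$, this proves \eqref{eq:absorb}.

Now apply Lemma \ref{lem:interp} with $n_2=\lceil\sigma n/\rho\rceil$ and $j=\lfloor\sigma n\rfloor\le\lfloor\rho n_2\rfloor$. Using \eqref{eq:absorb} on the second block, we get
\[
\Phi_\theta(n,j)\ge\Phi_\theta(n_1,0)-3\eta t\sigma n-2k^2\alpha\sigma n/\rho-o(n).
\]
We have $\Phi_0(n_1,0)\ge n\phi_\beta-2n_2-o(n)$. Since $n_1$ takes all large integer values, we also have $\Phi_1(n_1,0)\ge n\phi_\beta^+-2n_2-o(n)$ along a subsequence. The lemma follows from $(2+2k^2\alpha)/\rho\le\eta t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lln}]
The upper bound follows from $Z\le Z_\beta$ and the bounded differences inequality. For the lower bound, write $F=F_m$, and take $t,\sigma_0$ from Lemma \ref{lem:cheap} with $\eta=b/20$. Fix $0<\sigma\le\min(\sigma_0,\eta)$ so small that $\Delta=bt\sigma\le1/2$. We use $W_2$, with
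\[
M=\lfloor\sigma n\rfloor,\qquad L=e^{n(\phi+\Delta/10)},\qquad
N=\Big\lfloor\frac{b\sigma n}{3\log(1/\kappa)}\Big\rfloor .
\]
Choose $\beta_1$ with $\phi_{\beta_1}\le\phi+\Delta/20$. Then choose $\beta\ge t$ so large that $\beta_1/\beta<\Delta/20$ and that, for large $n$, the integer $r=\lceil n/\beta\rceil$ satisfies
\[
r\le m,\qquad2\binom mr\le e^{b\sigma n/20},\qquad\binom mr e^{3r}\le e^N .
\]
With high probability, every $R\subseteq[m]$ of size $r$ satisfies
\begin{equation}\label{eq:upperR}
Z(F\setminus R)\le e^{\beta_1r}Z_{\beta_1}(F)\le L .
\end{equation}

Let $X=\E_w\log\sum_xe^{-\beta V_F(x)}w_1(x)\cdots w_M(x)$. On average, at most $M^2/n$ fields act on a variable used by an earlier field. Removing them changes $\E X$ by at most $tM^2/n$. By symmetry and Lemma \ref{lem:cheap},
\[
\E X\ge\Phi_0(n,m,M)-tM^2/n\ge n(\phi-\Delta/4)-o(n).
\]
By bounded differences, with high probability $X\ge n(\phi-0.3\Delta)\ge-0.15n$.

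The assignments violating more than $r$ clauses contribute at most $2^ne^{-\beta r}\le e^{-0.3n}$ to the sum defining $X$. Every other assignment belongs to $S(F\setminus R)$ for some $R$ of size $r$. Jensen's inequality and the subadditivity of $z\mapsto z^{1/t}$ give
\[
e^{X/t}\le e^{-0.3n/t}+\sum_{|R|=r}\E_w\big[|S(F\setminus R)|_w^{1/t}\big].
\]
Hence, with high probability, some term of the last sum is at least $e^{X/t-b\sigma n/20}$. For the corresponding $R$, the bounds \eqref{eq:W2} and \eqref{eq:upperR} yield
\[
W_2(S(F\setminus R))\ge\exp(bM-0.4\,b\sigma n-0.05\,b\sigma n)>\kappa^{-N}.
\]
By Lemma \ref{lem:repair} and a union bound, the probability that such an $R$ exists and $0<Z(F)<2^{-N}z_{W_2}$ is at most $\binom mre^{3r-2N}\le e^{-N}$. Since $F$ is satisfiable with high probability, we conclude that with high probability
\[
\log Z(F)\ge\log L-tbM-N\ge n(\phi-2\Delta).
\]
Letting $\sigma\to0$ finishes the proof.
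\end{proof}

\subsection{Proof of Lemma \ref{lem:frozen}}\label{sec:frozen}

When $J$ is large, a hub is false with appreciable probability only if the other literals in the clause containing its negation are nearly frozen. The next lemma makes this precise, in both directions.

\begin{lemma}\label{lem:hub}
Let $m/n\to\alpha$, $F'=F_m$ and $F=F_{m+J+1}$. Let $\omega$ be a deterministic positive function that depends on at most $j$ coordinates. There is $\gamma=\gamma(k,J,\alpha)>0$ such that the following hold, with implied constants depending only on $k,J,\alpha$.
\begin{itemize}
\item[(a)] Let $\beta\ge1$, and let $\mu,\mu'$ be proportional to $\omega e^{-\beta V+H}$ for $F,F'$ respectively. For a uniform literal $\ell$,
\[
\E\mu(H_F)\le\gamma n\,\E\min\big\{1,\ e^{2k}(1-2^{-k})^J/\mu'(\ell)\big\}+O(j)+o(n).
\]
\item[(b)] Let $\mu,\mu'$ be proportional to $\omega\one_{S(F)}$ and $\omega\one_{S(F')}$, when these sets are nonempty. Let $g$ be the fraction of all literals with $\mu'(\ell)<(1-2^{1-k})^J/k$. Then
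\[
\E[\mu(H_F);\,Z(F)\ge1]\ge\frac{\gamma n}2\,\E[g^{k-1};\,Z(F')\ge1]-O(j)-o(n).
\]
\end{itemize}
\end{lemma}

\begin{proof}
A \emph{gadget} with hub $y$ is an ordered list of $J+1$ clauses of the following form. The first $J$ contain $y$ and are otherwise on disjoint sets of variables; their $v$ variables are called private. The last is $\neg y\vee c'$, where $c'$ is a $(k-1)$-clause with no private variable. A gadget is \emph{admissible} if its private variables do not occur in $F'$. If $I$ variables do not occur in $F'$, the number of admissible gadgets is
\[
G=\frac{2^v(I)_v}{((k-1)!)^J}\;2^{k-1}\binom{n-v}{k-1},
\]
where $(I)_v$ is the falling factorial.

Let $\Gamma(F,y)\in[0,1]$ be invariant under reordering of the clauses. Each hub of $F$ comes from $J!$ ordered lists of positions. Summing over these positions and over their contents gives
\begin{equation}\label{eq:mecke}
\E\sum_{y\text{ hub of }F}\Gamma(F,y)=\E\big[\Lambda\,\Gamma(F'\wedge\mathcal G,y)\big],
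\qquad\Lambda=\frac{(m+J+1)_{J+1}\,G}{J!\,|C_k(n)|^{J+1}} .
\end{equation}
On the right, $\mathcal G$ is a uniform admissible gadget given $F'$, and $y$ is its hub. We have $I/n\to e^{-k\alpha}$ in probability, and $J+1+v+(k-1)-k(J+1)=1$. So $\Lambda/n$ is bounded, and it converges in probability to a constant $\gamma>0$.

Apply \eqref{eq:mecke} with $\Gamma(F,y)=\mu(\neg y)$; in case (b), set $\Gamma=0$ for unsatisfiable $F$. Gadgets with a private variable on which $\omega$ depends contribute $O(j)+o(n)$. For all other gadgets, the private variables are uniform under $\mu'$ and independent of the remaining variables. The law of $c'$ is within $O(1/n)$ of uniform in total variation.

In case (a), ignore at first the change in $H$. Summing over the private variables shows that $y$ is false with probability
\[
\frac{p_\beta}{p_\beta+\mu'(c')+e^{-\beta}(1-\mu'(c'))},\qquad
p_\beta=\big(1-(1-e^{-\beta})2^{1-k}\big)^J\le(1-2^{-k})^J .
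\]
Adding the first $J$ clauses of the gadget does not change $H$, and adding the last changes it by at most $k$. So the true probability is at most $e^{2k}$ times the displayed one. Since $\mu'(c')\ge\mu'(\ell)$ for every $\ell\in c'$, this proves (a).

In case (b), the formula $F'\wedge\mathcal G$ is satisfiable exactly when $F'$ is. The hub is then false with probability $p_\infty/(p_\infty+\mu'(c'))$, where $p_\infty=(1-2^{1-k})^J$. This is at least $1/2$ if every literal of $c'$ has marginal less than $p_\infty/k$. The latter event has probability at least $g^{k-1}-O(1/n)$, which proves (b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:frozen}]
Put $\varepsilon=\eta^{k-1}/22$. Take $t,\sigma_0$ from Lemma \ref{lem:cheap}, applied with $\varepsilon$ in place of $\eta$. They do not depend on $J$, so we may choose
\[
J=\big\lceil2^k\big(t+2k+\log(1/\varepsilon)\big)\big\rceil,\qquad
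u=\log k-J\log(1-2^{1-k}).
\]
Then $u\le C(k,\eta)/d$ and $e^{2k}(1-2^{-k})^J\le\varepsilon e^{-t}$. We claim that
\begin{equation}\label{eq:plus}
\phi_\beta^+\le\phi_\beta+11\varepsilon\gamma\qquad\text{for all }\beta\ge t .
\end{equation}

Fix $0<\sigma\le\sigma_0$. By Lemma \ref{lem:cheap}, along a subsequence,
\begin{equation}\label{eq:subseq}
\Phi_1(n,\lfloor\sigma n\rfloor)\ge n(\phi_\beta^+-4\varepsilon t\sigma)-o(n).
\end{equation}
On the other hand, $\Phi_1(n,0)\le n\phi_\beta^++o(n)$. So for large $n$ in the subsequence there is $j<\lfloor\sigma n\rfloor$ with $\Phi_1(n,j)-\Phi_1(n,j+1)\le5\varepsilon t$. Let $\mu'$ be the Gibbs measure of $\Phi_1(n,j)$. A literal with $\mu'(\ell)<e^{-t}$ contributes at least $t-\log2\ge t/2$ to \eqref{eq:field}. Hence $\pp\{\mu'(\ell)<e^{-t}\}\le10\varepsilon+\sigma$ for a uniform literal $\ell$ on all $n$ variables.

Apply Lemma \ref{lem:hub}(a) with $F'=F_{\lfloor\alpha n\rfloor}$ and $\omega(x)=\exp(-t\sum_{i\le j}x_i)$. It gives
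\[
\E\mu(H_F)\le11\varepsilon\gamma n+O(\sigma n)+o(n).
\]
Jensen's inequality gives $\log\mu(e^{-H_F})\ge-\mu(H_F)$. Since the $J+1$ extra clauses of $F$ change each $\Phi_\theta$ by $O(1)$, we obtain
\[
\Phi_1(n,\lfloor\sigma n\rfloor)\le\Phi_1(n,j)\le\Phi_0(n,j)+\E\mu(H_F)+O(1)
\le n\big(\phi_\beta+11\varepsilon\gamma+O(\sigma)\big)+o(n).
\]
Comparing with \eqref{eq:subseq} and letting $\sigma\to0$ proves \eqref{eq:plus}.

The bound \eqref{eq:plus} controls the hard model at every large $n$, and not just along a subsequence. Let $m,\omega$ be as in Lemma \ref{lem:frozen}, and let $F,F',\mu,g$ be as in Lemma \ref{lem:hub}(b). When $F$ is satisfiable, Jensen's inequality gives, for every $\beta\ge t$,
\[
\mu(H_F)\le\log\mu(e^{H_F})\le\log\sum_xe^{-\beta V_F(x)+H_F(x)}-\log Z(F)+o(n).
\]
By \eqref{eq:Hlip}, the first term on the right has bounded differences. Together with Lemma \ref{lem:lln}, this shows that the right side is at most $n(\phi_\beta^+-\phi)+o(n)$ with high probability. Use $H_F\le n$ and \eqref{eq:plus}, and let $\beta\to\infty$, to get
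\[
\limsup_{n\to\infty}n^{-1}\E[\mu(H_F);\,Z(F)\ge1]\le11\varepsilon\gamma .
\]
Lemma \ref{lem:hub}(b) now gives $\limsup\E[g^{k-1};\,Z(F')\ge1]\le22\varepsilon=\eta^{k-1}$. By H\"older's inequality, $\limsup\E[g;\,Z(F')\ge1]\le\eta$. This is the assertion of the lemma.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:lip} and Theorem \ref{thm:main}}\label{sec:final}

We keep the notation $d=\as-\alpha$.

\begin{proof}[Proof of Theorem \ref{thm:lip}]
Take $u$ from Lemma \ref{lem:frozen} with $\eta=b/32$, and put $t=\max(1,u/\eta)=O_k(1/d)$. Let $N=N_0\lceil\sqrt n\,\rceil$, where the integer $N_0\ge6$ satisfies $4\exp(-c_0N_0^2)<1/4$. We use $W_2$ with $M=KN$ and $L=e^{q(m)}$. Note that $L\ge1$ for large $n$.

Write $S=S(F_m)$. When $S\ne\emptyset$, let $\mu_j$ be proportional to $w_1\cdots w_j\one_S$, and put
\[
Y=\E_w\log\frac{|S|}{|S|_w}=-\sum_{j=0}^{M-1}\E_w\log\mu_j(w_{j+1})\ge0 .
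\]
We have $-\log\mu_j(w_{j+1})\le u+t\,\one\{\mu_j(\ell_{j+1})<e^{-u}\}$. Lemma \ref{lem:frozen} holds for every admissible sequence of weights. It therefore holds uniformly over all products of at most $M=O(\sqrt n)$ fields. Thus, for large $n$,
\[
\E[Y;\,S\ne\emptyset]\le3\eta tM,\qquad\text{and so}\qquad\pp\{S\ne\emptyset,\ Y>btM/2\}<1/4 .
\]
It follows that, with probability at least $1/4$, we have both $|S|\ge L$ and $Y\le btM/2$. On this event, \eqref{eq:W2} and Jensen's inequality give $W_2(S)\ge e^{bM-Y/t}\ge e^{bM/2}>\kappa^{-N}$.

Apply Theorem \ref{thm:twoset} with $m'=m+\lceil\sqrt n\,\rceil$. We get
\[
\pp\{0<Z(F_{m'})<2^{-N}Le^{-tbM}\}<1/4 .
\]
Since $\pp\{Z(F_{m'})=0\}\to0$, we conclude that $q(m')\ge q(m)-N-tbM$ for large $n$. Finally, $N+tbM=O_k(\sqrt n/d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Until the proof of (ii), the letters $c,C$ denote positive constants that depend only on $k$ and may change from line to line. The size $n$ is large in terms of $k$ and $\alpha$.

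We first claim that all integers $m\le m'$ with $\alpha n/2\le m'\le(\alpha+d/2)n$ satisfy
\begin{equation}\label{eq:L}
q(m)-q(m')\le\frac Cd\,(m'-m+\sqrt n).
\end{equation}
Indeed, Theorem \ref{thm:lip} and a subsequence argument show that $q(i)-q(i+\lceil\sqrt n\,\rceil)\le C\sqrt n/d$ simultaneously for all $i$ with $\alpha/4\le i/n\le\alpha+d/2$. Summing proves \eqref{eq:L} when $m\ge\alpha n/4$. For smaller $m$, note that a satisfiable formula with $m'$ clauses has at least $2^{n-m'}$ solutions, because we can fix one true literal in each clause. Hence $q(m)-q(m')\le m'\log2\le2(m'-m)$.

After repeated clauses are removed, $F_{\mathbf m}$ has the law of $F(n,\alpha)$ if $\mathbf m$ is an independent Poisson variable with mean
\[
-|C_k(n)|\log\big(1-\alpha n/|C_k(n)|\big)=\alpha n+O(1).
\]
Put $m_0=\lfloor\alpha n\rfloor$.

\medskip\noindent\emph{Part (i).}
Let $N$ be an integer with $\sqrt n\le N\le\min\{fn,\ dn/(2K+2)\}$. The Poisson tail bound gives $\pp\{|\mathbf m-m_0|>N\}\le2e^{-cN^2/n}$. If $|m-m_0|\le N$, then \eqref{eq:L} and monotonicity give
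\[
q(m+KN)\ge q(m_0)-CN/d,\qquad q(m-KN)\le q(m_0)+CN/d .
\]
By Theorem \ref{thm:window},
\[
\pp\{Z\ge1,\ |\log Z-q(m_0)|>CN/d\}\le14e^{-cN^2/n}.
\]
Since $d\le2^k$, the allowed range of $N$ extends up to $cdn$. Dividing by $\pp\{Z\ge1\}\ge1/2$, we obtain
\begin{equation}\label{eq:median}
\pp\{|\log Z-q(m_0)|\ge s\mid Z\ge1\}\le C\exp(-cd^2s^2/n)
\end{equation}
for $C\sqrt n/d\le s\le cn$. Smaller $s$ are covered by increasing the prefactor. For $s>n$ the event is empty. The remaining $s$ are covered by monotonicity, after decreasing $c$. So \eqref{eq:median} holds for all $s\ge0$. Integrating it gives
\begin{equation}\label{eq:meanmed}
|n\psi_n-q(m_0)|\le C\sqrt n/d .
\end{equation}
We may therefore replace $q(m_0)$ by $n\psi_n$ in \eqref{eq:median}, at the cost of changing the constants. A final decrease of $c$ turns the prefactor into $2$.

\medskip\noindent\emph{Part (iii).}
Lemma \ref{lem:lln} gives $q(m_0)/n\to\phi(\alpha)$, so $\psi_n\to\phi(\alpha)$ by \eqref{eq:meanmed}. For the Lipschitz bound, take $m=\lfloor\alpha'n\rfloor$ and $m'=m_0$ in \eqref{eq:L}, divide by $n$, and apply Lemma \ref{lem:lln} again.

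\medskip\noindent\emph{Part (ii).}
Constants may now depend on $\alpha$. Let $\alpha n/2\le m\le m_0$ and $r\ge0$. By Theorem \ref{thm:window} and \eqref{eq:L}, we have $\log Z(F_m)\le q(m)+C\sqrt n$ with probability at least $0.9$. Also,
\[
\E[Z(F_{m+r})\mid F_m]=(1-2^{-k})^rZ(F_m).
\]
Markov's inequality therefore gives
\[
q(m+r)\le q(m)-2^{-k}r+C\sqrt n .
\]
Take $r=\lceil2^k(s+C'\sqrt n)\rceil$, with $C'$ a sufficiently large constant. If $s\le cn$ with $c$ small, then $m_0\pm2r$ lie between $\alpha n/2$ and $(\alpha+d/2)n$. The last display and \eqref{eq:meanmed} then yield
\[
q(m_0-r)\ge n\psi_n+s,\qquad q(m_0+r)\le n\psi_n-s .
\]
By Stirling's formula, each of the events $\{m_0-2r\le\mathbf m\le m_0-r\}$ and $\{m_0+r\le\mathbf m\le m_0+2r\}$ has probability at least $ce^{-Cr^2/n}$. Given the first, $\log Z\ge n\psi_n+s$ with probability at least $1/2$. Given the second, $-\infty<\log Z\le n\psi_n-s$ with probability at least $1/2-o(1)$. Since $r^2/n\le C(1+s^2/n)$, both lower bounds follow.
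\end{proof}

\end{document}
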